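\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dt}{\,\mathrm{d}^*t}
\renewcommand{\Re}{\operatorname{Re}}
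\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The error term in the sieve of Eratosthenes is Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the error $\Delta_n(x)$ in the approximation $x\varphi(n)/n$ to the number of integers up to $x$ that are coprime to $n$. We prove that its distribution over a period is asymptotically Gaussian along every sequence of moduli whose number of distinct prime factors tends to infinity. The same holds for $\log|\Phi_n|$ on the unit circle, where $\Phi_n$ is the cyclotomic polynomial. We also prove a central limit theorem for the number of integers free of prime factors $\le y$ in a random interval, for every length between $e^{\delta y}$ and half the period. In place of a fourth moment estimate, the proofs use a matrix Khintchine inequality for the divisors of a squarefree integer.
\end{abstract}
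\maketitle

\section{Introduction}
For an integer $n>1$, the error term in the sieve of Eratosthenes--Legendre is the $n$-periodic function
\[
\Delta_n(x):=\#\{1\le m\le x:(m,n)=1\}-\frac{\varphi(n)}{n}x=-\sum_{d\mid n}\mu(d)\Big\{\frac xd\Big\}.
\]
It satisfies $|\Delta_n(x)|\le 2^{\omega(n)-1}$, and its extreme values were studied by Vijayaraghavan \cite{Vij} and Lehmer \cite{Leh}. Its mean is zero, and its variance is known exactly (see \cite{PZ}):
\begin{equation}\label{eq:var}
\frac1n\int_0^n\Delta_n(x)^2\,dx=\sigma_n^2:=\frac{2^{\omega(n)}}{12}\cdot\frac{\varphi(n)}{n}.
\end{equation}

Most work on the distribution of $\Delta_n$ concerns the increments $\Delta_n(x+h)-\Delta_n(x)$, which count reduced residues in an interval of integer length $h$. Write $V_n(h)$ for their variance as $x$ ranges over $\{1,\dots,n\}$. Hooley \cite{Hoo} found Poisson behaviour at the scale of the mean gap when $n/\varphi(n)\to\infty$. Hausman and Shapiro \cite{HS} gave a formula for $V_n(h)$, and Montgomery and Vaughan \cite{MV} bounded the higher moments. These bounds were later refined as follows.

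\begin{thm}[{Montgomery \& Soundararajan, \cite[Theorem 1]{MS}}]\label{thm:MS}
Let $\mu_k$ be the $k$-th moment of a standard Gaussian. For each $k\ge1$,
\[
\frac1n\sum_{x=1}^n\big(\Delta_n(x+h)-\Delta_n(x)\big)^k=\mu_kV_n(h)^{k/2}+O_k\Big(h^{\frac k2-\frac1{7k}}\Big(\frac n{\varphi(n)}\Big)^{2^k-k/2}\Big).
\]
\end{thm}

This yields a Gaussian limit when $h\to\infty$ and $V_n(h)=h^{1-o(1)}$. In long intervals the variance is far smaller. For the primorial $n=\prod_{p\le y}p$, Gorodetsky \cite{Gor} evaluated $V_n(h)$ for $y\ge(2+\epsilon)\log h$, showed that it is governed by the count of smooth numbers, and left the higher moments for future work. If $h\ge n^\delta$, then $V_n(h)\le4\sigma_n^2=h^{o(1)}$, and Theorem \ref{thm:MS} gives no information about the distribution.

The obstacle is Diophantine. The function $\Delta_n(nx)$ is essentially a trigonometric sum whose frequencies are the divisors of $n$. Its fourth moment is therefore tied to the number of solutions of $d_1+d_2=d_3+d_4$ in divisors of $n$. For squarefree $n$ this number is expected to be $(2+o(1))4^{\omega(n)}$, whereas the bound proved by Letendre \cite[Theorem 3]{Let} is $O(7.88^{\omega(n)})$. To our knowledge, the limiting distribution of $\Delta_n$ has not been determined even for primorials. We determine it for all moduli.

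\begin{thm}\label{thm:A}
Let $n$ run through any sequence of integers with $\omega(n)\to\infty$.
\begin{enumerate}
\item If $x$ is uniform in $\{1,\dots,n\}$, or in $[0,n]$, then $\Delta_n(x)/\sigma_n$ converges in distribution to a standard Gaussian.
\item If $z$ is uniform on the unit circle and $\Phi_n$ is the $n$-th cyclotomic polynomial, then $\log|\Phi_n(z)|/(\pi\sigma_n)$ converges in distribution to a standard Gaussian.
\end{enumerate}
\end{thm}

\begin{rem}
Nothing is assumed about the size or the arithmetic of the prime factors. The condition $\omega(n)\to\infty$ is necessary in (1), since $\Delta_n/\sigma_n$ is bounded when $\omega(n)$ is. By \eqref{eq:var} and uniform integrability, the mean of $|\Delta_n|$ is asymptotic to $\sqrt{2/\pi}\,\sigma_n$.
\end{rem}

Our second theorem treats rough numbers in long intervals, with no exceptional lengths.

\begin{thm}\label{thm:B}
Fix $\delta\in(0,1)$. Let $n=\prod_{p\le y}p$, let $h=h(y)$ be any integer with $n^\delta\le h\le n/2$, and let $x$ be uniform in $\{1,\dots,n\}$. Then, as $y\to\infty$,
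\[
\frac{\#\{x<m\le x+h:(m,n)=1\}-h\varphi(n)/n}{\sqrt{V_n(h)}}
\]
converges in distribution to a standard Gaussian.
\end{thm}

\begin{rem}
The restriction $h\le n/2$ only reflects the symmetry $h\leftrightarrow n-h$. We do not treat lengths $h=n^{o(1)}$ here. Our method gives neither a rate of convergence nor the convergence of the fourth moment.
\end{rem}

Both theorems come from one result on sums over divisors, which needs some setup. Fix $K\ge2$. We call a triple $(n,\chi,w)$ \emph{admissible} if $n$ is squarefree, $\chi$ is a multiplicative function, $w:(0,\infty)\to(0,\infty)$ is continuous, and
\[
K^{-1}\le|\chi(p)|\le K,\qquad K^{-1}\le \frac{w(pt)}{w(t)}\le K\qquad(p\mid n,\ t>0).
\]
Let $\mathrm{d}^*t=dt/(t\log2)$, so that each interval $[d,2d)$ has measure $1$. Define a probability measure $\nu$ on the divisors of $n$ by
\[
\nu(d):=\frac{|\chi(d)|^2}{\CN^2}\int_d^{2d}w(t)^2\dt,
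\]
where $\CN>0$ is the normalizing constant. We put $w_d:=\int_d^{2d}w(t)\dt$ and
\[
F(x):=\frac1{\CN}\sum_{d\mid n}\chi(d)w_d\,e(dx),\qquad \lambda:=\sup_{t>0}\nu(t/2<d\le t).
\]

\begin{thm}\label{thm:C}
Fix $K\ge 2$, non-zero integers $a_1,\dots,a_r$ and complex numbers $c_1,\dots,c_r$. For an admissible triple and real numbers $\tau_1,\dots,\tau_r$, let
\begin{equation}\label{eq:S}
S(x):=\Re\sum_{j=1}^rc_jF(a_jx+\tau_j).
\end{equation}
Then, as $\lambda\to0$, uniformly in the triple and in the $\tau_j$,
\begin{equation}\label{eq:char}
\int_0^1e^{iS(x)}\,dx=\exp\big(-\tfrac12\|S\|_2^2\big)+o(1).
\end{equation}
\end{thm}

We outline the proof. Grouping the divisors by size writes $S$ as an approximate sum of martingale differences, as is customary for lacunary series \cite{PS}. By McLeish's theorem it then suffices to show that the quadratic variation is nearly constant. This is usually done with a fourth moment, as in the work of Soundararajan and Xu \cite{SX} on random multiplicative functions. We use only moments of some order $q$ slightly larger than $2$.

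Removing one prime at a time, as in Chang \cite{Cha}, bounds $\|F\|_q$ with a loss of $C^{\omega(n)}$. Proposition \ref{prop:moment} removes this loss, and does so for sums with matrix coefficients, in the spirit of the non-commutative Khintchine inequality \cite{LP}. Its arithmetic input is that the prime powers exactly dividing a non-zero integer $m$ have product at most $|m|$. This is the principle behind Gallagher's larger sieve \cite{Gal}. We express it through a sum of non-negative local energies, a viewpoint familiar from arithmetic potential theory \cite{FRL}, and apply the Stroock--Varopoulos inequality \cite{Var} (see \cite{OZ} for non-commutative versions).

The matrix bound shows that the divisors which are multiples of a prime $p\mid n$ barely interact with the others in the quadratic variation. An extremal fluctuation of the quadratic variation must then be nearly $1/p$-periodic for almost every $p\mid n$. Its frequencies are too small for this, unless the fluctuation vanishes.

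\subsection*{Notation}
The letter $p$ is reserved for primes, $\omega(n)$ counts the distinct primes dividing $n$, and $P^+(n)$ is the largest of them. We set $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$, and $\|t\|_\T$ is the distance from $t$ to $\Z$. Unmarked integrals are over $\T$. For a function $G$ on $\T$, let
\[
\Pi_mG(x):=\frac1m\sum_{b=1}^mG(x+b/m).
\]
This is the projection onto the frequencies divisible by $m$, and it contracts every $L^s$ norm. Implied constants may depend on $K$, $\delta$, the $a_j$ and the $c_j$. Throughout, $\rho:=K^4/(1+K^4)$.

\section{Auxiliary Lemmas}

\subsection{Matrix-Valued Functions}
By a \emph{matrix function} we mean a bounded measurable map $G$ from $\T$ to the operators on a Hilbert space, such that $G=EGE$ for some constant orthogonal projection $E$ of finite rank. We write $|G|=(G^*G)^{1/2}$ and
\[
\|G\|_s:=\Big(\int\tr|G(x)|^s\,dx\Big)^{1/s}.
\]
These norms obey H\"older's inequality. We also use the following standard facts.
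\begin{itemize}
\item One has $(\Pi_mG)^*(\Pi_mG)\le\Pi_m(G^*G)$.
\item If $G\ge0$ and $0<\beta\le1$, then $\int G^\beta\le(\int G)^\beta$ (operator concavity).
\item (Three lines theorem; see \cite{PX}.) Let $G_z$ be uniformly bounded matrix functions with a common $E$, defined on a closed strip inside $0<\Re z\le1$. Suppose that for each $x$ they are continuous in $z$, and analytic in the interior. Then $\beta\mapsto\sup_{t\in\R}\|G_{\beta+it}\|_{1/\beta}$ is log-convex.
\end{itemize}
Complex powers of a non-negative matrix are taken to vanish on its kernel.

Let $2<q\le3$. For a non-zero self-adjoint matrix function $G$, we measure the overlap between its translates by multiples of $1/m$ in two ways:
\[
\kappa_m(G):=\frac{\|\Pi_m|G|^{q/2}\|_2}{\|G\|_q^{q/2}},\qquad [G]_m:=\sup_a\|aG\|_{4q/(4+q)}.
\]
The supremum is over $1/m$-periodic matrix functions $a$ with $\|a\|_4\le1$.

\begin{lem}\label{lem:compare}
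We have $\kappa_m(G)\le[G]_m/\|G\|_q\le\kappa_m(G)^{1/4}$.
\end{lem}
\begin{proof}
Assume that $\|G\|_q=1$ and put $P=|G|^q$. For $a$ as above and $0\le\beta\le3/4$, let
\[
N_a(\beta):=\|aP^\beta\|_{1/(\beta+1/4)}.
\]
H\"older's inequality gives $N_a\le1$. The three lines theorem, applied to $aP^{z-1/4}$, shows that $N_a$ is log-convex. Since $1/4<1/q<1/2$, convexity on $[0,1/q]$ and on $[1/4,3/4]$ gives respectively
\[
N_a(1/4)\le N_a(1/q)^{1/2},\qquad N_a(1/q)\le N_a(1/4)^{1/2}.
\]
As $G$ is $|G|$ times a unitary, $\sup_aN_a(1/q)=[G]_m$. Also $N_a(1/4)^2=\int\tr(a^*a\,\Pi_mP^{1/2})$, and the supremum of this over $a$ is $\kappa_m(G)$. The lemma follows.
\end{proof}

The next lemma says that two functions of small overlap add almost as if they had disjoint supports. It will be important that the loss has an exponent proportional to $q-2$.

\begin{lem}\label{lem:disjoint}
Let $Y,Y'$ be self-adjoint matrix functions with $\Pi_pY=0$, $\Pi_pY'=Y'$ and $\kappa_p(Y)\le\kappa$. Then
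\[
\|Y+Y'\|_q^q\le(1+2\sqrt\kappa)^{2(q-2)}\big(\|Y\|_q^q+\|Y'\|_q^q\big).
\]
\end{lem}
\begin{proof}
Assume that $\|Y\|_q^q+\|Y'\|_q^q=1$. For $1/4\le\Re z\le1/2$ put $Y_z=\operatorname{sgn}(Y)|Y|^{qz}$, define $Y_z'$ likewise, and let
\[
G_z:=Y_z-\Pi_pY_z+Y_z'.
\]
Then $G_{1/q}=Y+Y'$. If $\Re z=1/2$, then $\|G_z\|_2\le1$, because $Y_z-\Pi_pY_z$ is orthogonal to $Y_z'$.

Now let $\Re z=1/4$, and put $Z=|Y|^{q/2}$ and $Z'=|Y'|^{q/2}$. We have $Y_z^*Y_z=Y_zY_z^*=Z$, and similarly for $Y_z'$. Moreover $\|Z\|_2^2+\|Z'\|_2^2=1$ and $\|\Pi_pZ\|_2\le\kappa$. It follows that $\|\Pi_pY_z\|_4^2\le\kappa$, and that
\[
\|Y_z^*Y_z'\|_2^2=\int\tr(ZZ')=\int\tr\big((\Pi_pZ)Z'\big)\le\kappa.
\]
Therefore
\[
\|Y_z+Y_z'\|_4^2\le\|Z+Z'\|_2+2\|Y_z^*Y_z'\|_2\le\sqrt{1+2\kappa}+2\sqrt\kappa\le(1+\sqrt\kappa)^2,
\]
so $\|G_z\|_4\le1+2\sqrt\kappa$. Since $1/q=\vartheta/4+(1-\vartheta)/2$ with $\vartheta=2(q-2)/q$, the three lines theorem completes the proof.
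\end{proof}

\subsection{Multiples of Primes}
The following lemma is needed only for Theorem \ref{thm:B}.

\begin{lem}\label{lem:primes}
Let $y\to\infty$, and let $\beta,\epsilon\ge0$ tend to $0$. If $\|p\beta\|_\T\le\epsilon$ for $\gg\pi(y)$ primes $p\le y$, then $y\beta\to0$.
\end{lem}
\begin{proof}
Otherwise $y\beta\to b\in(0,\infty]$ along a subsequence. If $b<\infty$, then by the prime number theorem the numbers $p\beta$ become uniformly distributed in $[0,b]$, contrary to the hypothesis.

Suppose that $b=\infty$. Vinogradov's estimate and the Siegel--Walfisz theorem \cite[Chapters 25--26]{Dav} have the following standard consequence: if $|\sum_{p\le y}e(p\gamma)|\ge c\pi(y)$, then $\|r\gamma\|_\T\ll_c1/y$ for some integer $1\le r\ll_c1$. Since $\beta\to0$ and $y\beta\to\infty$, we get $\sum_{p\le y}e(kp\beta)=o(\pi(y))$ for each fixed $k\ne0$. By Weyl's criterion the numbers $p\beta$ equidistribute modulo $1$, which is again a contradiction.
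\end{proof}

\section{Probabilistic Tools}

\subsection{Random Divisors}
Let $(n,\chi,w)$ be admissible, and let $d$ have law $\nu$. From the definition,
\begin{equation}\label{eq:flip}
K^{-4}\le\nu(pd)/\nu(d)\le K^4\qquad(pd\mid n).
\end{equation}
Thus the probability that $p\mid d$, conditional on any information about the other prime factors of $d$, lies in $[1-\rho,\rho]$.

\begin{lem}\label{lem:divisor}
The following statements hold.
\begin{enumerate}
\item We have $\lambda\ge2^{-\omega(n)}$. If $w=1$ and $n>1$, then $\lambda\ll\omega(n)^{-1/2}$.
\item If a prime $\ell\nmid n$ exceeds $j\ge1$ of the prime factors of $n$, then $\nu(d\equiv b\bmod\ell)\le\rho^{\log j/\log3}$ for every $b$.
\item Let $\beta_p\in[0,1]$ and $B=\sum_{p\mid n}\beta_p>0$. With probability $1-O(1/B)$, both $\sum_{p\mid d}\beta_p$ and $\sum_{p\mid n/d}\beta_p$ are at least $(1-\rho)B/2$.
\end{enumerate}
\end{lem}
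\begin{proof}
(1) Some divisor has mass at least $2^{-\omega(n)}$. If $w=1$, then $\log d$ is a sum of $\omega(n)$ independent variables, each of which lies in any given interval of length $1/2$ with probability at most $\rho$. The Kolmogorov--Rogozin inequality \cite[Chapter III]{Pet} then bounds the probability that $\log d$ lies in such an interval by $O(((1-\rho)\omega(n))^{-1/2})$.

(2) Among the $j$ primes choose a maximal set $R$ whose $2^{|R|}$ subproducts are distinct modulo $\ell$. Each of the $j$ primes is congruent to a ratio of two subproducts. These primes are distinct modulo $\ell$, so $j\le3^{|R|}$. Given the prime factors of $d$ outside $R$, at most one choice of those in $R$ gives $d\equiv b$. That choice has conditional probability at most $\rho^{|R|}$.

(3) Revealing the primes one at a time, we can couple the variables $\one_{p\mid d}$ so that they dominate independent Bernoulli variables of mean $1-\rho$. The same holds for the variables $\one_{p\nmid d}$. Now apply Chebyshev's inequality.
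\end{proof}

\subsection{Dyadic Martingales}
For an integer $b\ge1$, let $\E_b$ denote averaging over the dyadic intervals of length $2^{-b}$ in $[0,1)$. For $b\le0$, let $\E_bG=\int G$.

\begin{lem}\label{lem:dyadic}
Let $G$ be a trigonometric polynomial whose frequencies satisfy $0<N_1\le|m|\le N_2$. Then
\[
\|G-\E_bG\|_2\ll2^{-b}N_2\|G\|_2,\qquad\|\E_bG\|_2\ll(2^b/N_1)^{1/2}\|G\|_2.
\]
\end{lem}
\begin{proof}
Both bounds are trivial for $b\le0$. For $b\ge1$, the first follows from Poincar\'e's inequality on each dyadic interval and the bound $\|G'\|_2\le2\pi N_2\|G\|_2$. For the second we may assume $2^b\le N_1$. Let $H$ be the primitive of $G$ with mean zero, so that $\|H\|_2\le\|G\|_2/N_1$. Then
\[
\|\E_bG\|_2^2\le4^{b+1}\cdot2^{-b}\sum_{j=1}^{2^b}|H(j2^{-b})|^2\le4^{b+1}\big(\|H\|_2^2+2^{1-b}\|H\|_2\|G\|_2\big),
\]
where we compared $|H(j2^{-b})|^2$ with the mean of $|H|^2$ on the adjacent interval. This gives the claim.
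\end{proof}

We use the following special case of the martingale central limit theorem.

\begin{lem}[{McLeish, \cite[Theorem 2.3]{McL}}]\label{lem:McL}
Consider an array of real martingale difference sequences $(\xi_k)_k$ such that $\E\max_k\xi_k^2\to0$ and $\sum_k\xi_k^2\to v$ in probability, where $v>0$ is a constant. Then $\sum_k\xi_k$ converges in distribution to a centred Gaussian of variance $v$.
\end{lem}

\section{Reduction to Sums over Divisors}
Here we deduce Theorems \ref{thm:A} and \ref{thm:B} from Theorem \ref{thm:C}. Both sides of \eqref{eq:char} are Lipschitz functions of $S\in L^2(\T)$. So a sequence of real functions of norm $1$ is asymptotically standard Gaussian if, for each $\epsilon>0$, it is eventually within $\epsilon$ of sums \eqref{eq:S} with $\lambda\to0$. The $a_j$ may be drawn from a finite set and the $c_j$ from a bounded set, with $r$ bounded, as one sees by passing to subsequences.

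If $n_0$ is the radical of $n$, then $\Delta_n=\Delta_{n_0}$, $\sigma_n=\sigma_{n_0}$ and $\Phi_n(z)=\Phi_{n_0}(z^{n/n_0})$. We may therefore assume that $n>1$ is squarefree. Define in $L^2(\T)$
\[
G(x):=\sum_{d\mid n}\mu(d)\sum_{k\ge1}\frac{e(kdx)}k.
\]
The Fourier series of $\{x\}-1/2$ and of $\log|1-e(x)|$ give, almost everywhere,
\begin{equation}\label{eq:G}
\Delta_n(nx)=\frac{\mu(n)}\pi\Im G(x),\qquad\log|\Phi_n(e(x))|=-\mu(n)\Re G(x).
\end{equation}
The coefficient of $e(mx)$ in $G$ is $m^{-1}\prod_{p\mid(m,n)}(1-p)$. Hence
\[
\|G\|_2^2=\zeta(2)\prod_{p\mid n}(2-2/p)=2\pi^2\sigma_n^2,
\]
and $\Re G$ and $\Im G$ both have norm $\pi\sigma_n$. For the rest of this section let $\chi(d)=\mu(d)\varphi(d)/d$. Writing $m=kd$ with $d=(m,n)$, we obtain
\begin{equation}\label{eq:Gk}
G(x)=\sum_{k\ge1}\frac1k\sum_{\substack{d\mid n\\(k,n)\mid d}}\chi(d)e(kdx),
\end{equation}
and the frequencies $kd$ in this double sum are distinct.

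\begin{proof}[Proof of Theorem \ref{thm:A}]
The triple $(n,\chi,1)$ is admissible with $K=2$, and $\lambda\to0$ by Lemma \ref{lem:divisor}(1). Equation \eqref{eq:Gk} is the orthogonal expansion
\[
\frac{G(x)}{\CN}=\sum_{k\ge1}\frac1k(\Pi_{(k,n)}F)(kx).
\]
Since $\|F\|_2=1$, we have $\sigma_n\asymp\CN$, and the terms with $k>k_0$ have total norm $O(k_0^{-1/2})$. The real and imaginary parts of the remaining sum have the form \eqref{eq:S}. By \eqref{eq:G}, this proves (2), and (1) for real $x$. The case of integer $x$ follows, because $|\Delta_n(x)-\Delta_n(\lfloor x\rfloor)|\le1$ and $\sigma_n\to\infty$.
\end{proof}

Now let $n,h,y$ be as in Theorem \ref{thm:B}, with $y$ large, and put $\theta=h/n$. Let
\[
T(z):=\sum_{d\mid n,\ d\ge z}\chi(d)^2.
\]
We claim that there is a constant $C_\delta\ge2$ such that
\begin{equation}\label{eq:doubling}
T(z/y)\le C_\delta T(z)\qquad(0<z\le n^{1-\delta}).
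\end{equation}
Indeed, if $z/y\le d<z$, then $n/d>n^\delta$, so $n/d$ has at least $\delta\pi(y)/2$ prime factors exceeding $\sqrt y$. Any two of them give a divisor $dpp'\ge z$ with $\chi(dpp')^2\ge\chi(d)^2/2$. Each divisor arises at most $\pi(y)^2$ times in this way, and \eqref{eq:doubling} follows.

We choose
\[
K:=\sqrt{2C_\delta},\qquad\alpha:=\frac{\log K}{\log y},\qquad w(t):=\min\{1,(\theta t)^\alpha\}.
\]
Then $(n,\chi,w)$ is admissible, and $\alpha\to0$.

\begin{lem}\label{lem:primorial}
For this triple and large $y$, we have $\lambda\ll1/\log y$ and $\sum_{d\mid n}\nu(d)\|d\theta\|_\T^2\gg1$.
\end{lem}
\begin{proof}
Choose primes $p_i\in(4^i/2,4^i]$ for $1\le i\le\log y/\log4$. Given $t$, consider the map on the divisors in $(t/2,t]$ which inserts or deletes the factor $p_i$. Its image lies in $(p_it/2,p_it]\cup(t/(2p_i),t/p_i]$, so the images for distinct $i$ are disjoint. By \eqref{eq:flip}, each has mass at least $K^{-4}\nu(t/2<d\le t)$. This proves the first bound.

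If $y^{-j-1}\le d\theta<y^{-j}$ with $j\ge0$, then $w\le K^{1-j}$ on $[d,2d)$. So \eqref{eq:doubling} gives
\[
\CN^2\le T(1/\theta)\Big(1+\sum_{j\ge0}K^{2-2j}C_\delta^{j+1}\Big)\ll T(1/\theta).
\]
In other words,
\begin{equation}\label{eq:mass}
\nu(d\theta\ge1)\gg1.
\end{equation}

Suppose that $\sum_d\nu(d)\|d\theta\|_\T^2\to0$ along a sequence $y\to\infty$. By \eqref{eq:flip}, $\sum_{d\mid n/p}\nu(d)\|pd\theta\|_\T^2$ also tends to $0$, uniformly in $p\le y$. Markov's inequality and Lemma \ref{lem:divisor}(3) then provide $\epsilon\to0$ and a set $\CD$ of divisors, with $\nu(\CD)\to1$, such that every $d\in\CD$ satisfies
\[
d\ge n^{(1-\rho)/2},\qquad\|d\theta\|_\T\le\epsilon,\qquad\#\{p\le y:\|pd\theta\|_\T\le\epsilon\}\gg\pi(y).
\]
By Lemma \ref{lem:primes}, $\|d\theta\|_\T=o(1/y)$ uniformly on $\CD$. Thus there are fractions $r(d)\in d^{-1}\Z$ with $|\theta-r(d)|=o(1/(yd))$. Let $b(d)$ be the reduced denominator of $r(d)$, which divides $d$.

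If $d$ and $d/p$ both lie in $\CD$, then $r(d)$ and $r(d/p)$ are elements of $d^{-1}\Z$ at distance $o(1/d)$. They are therefore equal, and $p\nmid b(d)$. Using \eqref{eq:flip} again, we find that
\[
\sum_{d\in\CD}\nu(d)\log b(d)\le K^4(1-\nu(\CD))\log n=o(\log n).
\]
After removing a set of mass $o(1)$ from $\CD$, we may assume that $b(d)=n^{o(1)}$ on $\CD$. All the fractions $r(d)$ lie within $n^{-(1-\rho)/2}$ of $\theta$, so they must coincide. Their common denominator divides every $d\in\CD$, and it equals $1$ because $\nu(p\mid d)\le\rho$ for each $p$. As $0<\theta\le1/2$, the common fraction is $0$. Hence $d\theta=o(1)$ on $\CD$, contradicting \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Since $h$ is an integer, $\Delta_n(x+h)-\Delta_n(x)$ depends only on $\lfloor x\rfloor$. By \eqref{eq:G} it has the law of $\mu(n)\pi^{-1}\Im H$, where
\[
H(x):=G(x+\theta)-G(x)=\sum_{k\ge1}\frac1k\sum_{\substack{d\mid n\\(k,n)\mid d}}\chi(d)\big(e(kd\theta)-1\big)e(kdx).
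\]
We have $\chi(d)^2\ge\CN^2\nu(d)$. So the terms with $k=1$ and Lemma \ref{lem:primorial} give
\[
2\pi^2V_n(h)=\|H\|_2^2\gg\CN^2.
\]

Put $z=d\theta$. Once $\alpha\le1/4$, we have $w_d\ge\min\{1,z\}^{1/4}$, and hence
\[
|e(kz)-1|\ll k^{1/4}w_d.
\]
If $z\ge1$, then $w_d=1$. If $z<1$, then
\[
(1-w_d)|e(kz)-1|\ll\alpha kz\log(1/z)\ll\alpha kw_d.
\]
Since $\sum_d\chi(d)^2w_d^2\le\CN^2$, Parseval's identity shows that
\[
\Big\|\frac{H(x)}{\CN}-\sum_{k\le k_0}\frac{(\Pi_{(k,n)}F)(kx+k\theta)-(\Pi_{(k,n)}F)(kx)}k\Big\|_2\ll k_0^{-1/4}+\alpha k_0^{1/2}.
\]
The imaginary part of the sum over $k\le k_0$ has the form \eqref{eq:S}, and $\lambda\to0$. Letting $y\to\infty$ and then $k_0\to\infty$ proves the theorem.
\end{proof}

\section{A Moment Bound with Matrix Coefficients}\label{sec:moment}
Let $\CH=L^2((0,\infty),\mathrm{d}^*t)$. To an admissible triple we attach the vectors $u_d\in\CH$ and the $\CH$-valued polynomial
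\[
u_d:=\CN^{-1}\chi(d)\,w\one_{[d,2d)},\qquad\bF(x):=\sum_{d\mid n}e(dx)u_d.
\]
Note that $\|u_d\|^2=\nu(d)$. Given a positive integer $\ell$ coprime to $n$, let $v_d\in\C^\ell$ be the standard basis vector indexed by $d\bmod\ell$. Define an operator $A(x):\C^\ell\to\CH$, and a self-adjoint matrix function $X$ on $\CH\oplus\C^\ell$, by
\[
A(x):=\sum_{d\mid n}e(dx)u_dv_d^*,\qquad X:=\begin{pmatrix}0&A\\A^*&0\end{pmatrix}.
\]
Finally, put
\[
\eta:=\max\Big\{\lambda,\ \max_b\nu(d\equiv b\bmod\ell)\Big\}\le1.
\]
The following proposition is the main estimate of the paper.

\begin{prop}\label{prop:moment}
There exist $q\in(2,3]$ and $c,C>0$, depending only on $K$, such that $\|X\|_q\le C\eta^c$ for every admissible triple and every $\ell$ coprime to $n$. In particular, taking $\ell=1$, we have $\int\|\bF(x)\|^q\,dx\ll1$.
\end{prop}

We first show that if $\|X\|_q$ is large, then the translates of $X$ by multiples of $1/p^2$ have small overlap for some $p\mid n$.

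\begin{lem}\label{lem:height}
For $2<q\le3$ and $n>1$, we have
\[
\min_{p\mid n}\kappa_{p^2}(X)^2\le\frac{(q-2)^2}4+\frac3{\log n}+\frac{4\eta^{q/2-1}}{\|X\|_q^q}.
\]
\end{lem}
\begin{proof}
For $m\in\Z$ let
\[
\psi(m):=\tfrac12\log(1+m^2)+\sum_{p\mid n,\ p\nmid m}\log p.
\]
The identities
\[
\tfrac12\log(1+m^2)=\int_0^\infty(1-\cos mt)\frac{e^{-t}}t\,dt,\qquad\one_{p\nmid m}=\frac1p\sum_{b=1}^p\Big(1-\cos\frac{2\pi mb}p\Big)
\]
show that $\psi(m)=\int_\R(1-\cos2\pi mt)\,dJ(t)$ for a positive measure $J$. For self-adjoint matrix functions $G,G'$ put
\[
\CE(G,G'):=\frac12\int_\R\int\tr\big[(G(x+t)-G(x))(G'(x+t)-G'(x))\big]\,dx\,dJ(t).
\]
If $G=G'$, or if $G$ is a trigonometric polynomial, then Parseval's identity gives
\[
\CE(G,G')=\sum_m\psi(m)\tr\big(\widehat G(m)\widehat{G'}(m)^*\big).
\]
We estimate $\CE(Z,Z)$ for $Z:=|X|^{q/2}$ from above and from below.

\textbf{Upper bound.} Let $C_q=q^2/(4(q-1))$. For real $a,b$, the Cauchy--Schwarz inequality applied to $\int_b^a|t|^{q/2-1}dt$ gives
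\[
\big(|a|^{q/2}-|b|^{q/2}\big)^2\le C_q(a-b)\big(a|a|^{q-2}-b|b|^{q-2}\big).
\]
This passes to matrices. Indeed, if self-adjoint matrices $P,P'$ have orthonormal eigenbases $(e_i),(e_j')$ with eigenvalues $a_i,b_j$, then for any real functions $f,g$,
\[
\tr\big[(f(P)-f(P'))(g(P)-g(P'))\big]=\sum_{i,j}(f(a_i)-f(b_j))(g(a_i)-g(b_j))|\langle e_i,e_j'\rangle|^2.
\]
It follows that $\CE(Z,Z)\le C_q\CE(X,X|X|^{q-2})$.

The frequencies of $X$ are the numbers $\pm d$ with $d\mid n$, and
\[
\psi(\pm d)=\log n+\tfrac12\log(1+d^{-2}).
\]
So the Fourier multiplier $\psi$ sends $X$ to $(\log n)X+X'$, where
\[
\|X'\|_q\le\sum_{m\ne0}\frac{\|\widehat X(m)\|_q}{2m^2}\le2\|X\|_q.
\]
By H\"older's inequality we conclude that
\begin{equation}\label{eq:upper}
\CE(Z,Z)\le C_q(\log n+2)\|X\|_q^q.
\end{equation}

\textbf{Lower bound.} For $m\ne0$ we have $\log|m|\ge\sum_{p\mid n}(\one_{p\mid m}+\one_{p^2\mid m})\log p$, and so
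\[
\psi(m)\ge\log n+\sum_{p\mid n}\one_{p^2\mid m}\log p.
\]
At $m=0$ the left side is $0$ and the right side is $2\log n$. As $\|Z\|_2^2=\|X\|_q^q$, we get
\begin{equation}\label{eq:lower}
\CE(Z,Z)\ge(\log n)\|X\|_q^q+\sum_{p\mid n}(\log p)\|\Pi_{p^2}Z\|_2^2-2(\log n)\tr\big(\widehat Z(0)^2\big).
\end{equation}
To bound the last term, observe that
\[
\int X^2=\Big(\sum_du_du_d^*\Big)\oplus\Big(\sum_d\nu(d)v_dv_d^*\Big).
\]
This operator has trace $2$. Its norm is at most $\eta$, since for $\xi\in\CH$,
\[
\sum_d|\langle u_d,\xi\rangle|^2\le\sum_d\nu(d)\int_d^{2d}|\xi(t)|^2\dt\le\lambda\|\xi\|^2.
\]
Operator concavity gives $0\le\widehat Z(0)\le(\int X^2)^{q/4}$, and hence $\tr(\widehat Z(0)^2)\le2\eta^{q/2-1}$.

Now compare \eqref{eq:upper} with \eqref{eq:lower} and divide by $\|X\|_q^q\log n$. Since $C_q-1\le(q-2)^2/4$ and $2C_q\le3$, the claimed bound holds for the average of $\kappa_{p^2}(X)^2$ with weights $\log p/\log n$. It therefore holds for the minimum.
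\end{proof}

Next we describe how to remove a prime $p\mid n$. The triples
\[
(n/p,\chi,w)\quad\text{and}\quad(n/p,\chi,w(p\,\cdot))
\]
are admissible. We mark the objects attached to them by the subscripts $0$ and $1$ respectively. Put $\rho_0=\nu(p\nmid d)$ and $\rho_1=\nu(p\mid d)$; both lie in $[1-\rho,\rho]$. Then $\nu_0$ is the law of $d$ given $p\nmid d$, and $\nu_1$ is the law of $d/p$ given $p\mid d$. Consequently
\begin{equation}\label{eq:children}
\lambda_i\le\lambda/(1-\rho),\qquad\eta_i\le\eta/(1-\rho)\qquad(i=0,1).
\end{equation}
Let $U$ be the unitary operator on $\CH$ given by $(U\xi)(t)=\chi(p)|\chi(p)|^{-1}\xi(t/p)$. Then
\begin{equation}\label{eq:recF}
\bF(x)=\sqrt{\rho_0}\,\bF_0(x)+\sqrt{\rho_1}\,U\bF_1(px).
\end{equation}
If $W$ is the direct sum of $U$ and the permutation $v_d\mapsto v_{pd}$ of the basis of $\C^\ell$, then also
\begin{equation}\label{eq:recX}
X(x)=\sqrt{\rho_0}\,X_0(x)+\sqrt{\rho_1}\,WX_1(px)W^*.
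\end{equation}
Here $\Pi_p$ annihilates the first summand and fixes the second. Moreover $A_0=RA_1$, where $R$ is multiplication on $\CH$ by the function
\[
\frac{\CN_1w(t)}{\CN_0w(pt)}\in[K^{-2},K^2].
\]
This relation lets us turn information modulo $p^2$ about $X$ into information modulo $p$ about $X_0$.

\begin{lem}\label{lem:transfer}
There is a constant $C_1$, depending only on $K$, such that $\kappa_p(X_0)\le C_1\kappa_{p^2}(X)^{1/4}$ for all $2<q\le3$.
\end{lem}
\begin{proof}
We have $X_0=(R\oplus1)X_1(R\oplus1)$, so $[X_0]_p\le K^4[X_1]_p$. If $a$ is $1/p$-periodic, then $a'(x)=a(px)W^*$ is $1/p^2$-periodic and $\|a'\|_4=\|a\|_4$. By \eqref{eq:recX},
\[
\Pi_p(a'X)(x)=\sqrt{\rho_1}\,a(px)X_1(px)W^*.
\]
Hence $\sqrt{\rho_1}\,[X_1]_p\le[X]_{p^2}$. We also have $\|X\|_q\le\|X_0\|_q+\|X_1\|_q\le(1+K^2)\|X_0\|_q$. Two applications of Lemma \ref{lem:compare} now give
\[
\kappa_p(X_0)\le\frac{[X_0]_p}{\|X_0\|_q}\ll\frac{[X]_{p^2}}{\|X\|_q}\le\kappa_{p^2}(X)^{1/4}.\qedhere
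\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
Choose $\kappa>0$ with $(1+2\sqrt\kappa)^4\le\rho^{-1/2}$, and put $\epsilon=(\kappa/C_1)^8$. Next choose $q\in(2,3]$ with $(q-2)^2\le\epsilon$. Finally choose $0<c\le1/2-1/q$ with
\begin{equation}\label{eq:c}
\rho^{(q-2)/(4q)}(1-\rho)^{-c}\le1.
\end{equation}
We argue by induction on $\omega(n)$.

\textbf{Case 1: $\log n<12/\epsilon$.} Here $\|X\|_q\le2n$ and $\eta\ge1/n$, so the bound holds if $C$ is large enough. This includes $n=1$.

\textbf{Case 2: $\|X\|_q^q<8\eta^{q/2-1}/\epsilon$.} The bound again holds if $C$ is large enough, since $c\le1/2-1/q$.

\textbf{Case 3: neither inequality holds.} By Lemma \ref{lem:height}, there is a prime $p\mid n$ with $\kappa_{p^2}(X)^2\le\epsilon$. Lemma \ref{lem:transfer} gives $\kappa_p(X_0)\le\kappa$. Applying Lemma \ref{lem:disjoint} to \eqref{eq:recX}, we obtain
\[
\|X\|_q^q\le(1+2\sqrt\kappa)^{2(q-2)}\big(\rho_0^{q/2}\|X_0\|_q^q+\rho_1^{q/2}\|X_1\|_q^q\big)\le\rho^{(q-2)/4}\max_i\|X_i\|_q^q,
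\]
because $\rho_0^{q/2}+\rho_1^{q/2}\le\rho^{(q-2)/2}$. The induction hypothesis, together with \eqref{eq:children} and \eqref{eq:c}, yields $\|X\|_q\le C\eta^c$ with the same constant $C$.
\end{proof}

\section{Proof of the Central Limit Theorem}
From now on $q$ is the exponent of Proposition \ref{prop:moment}. We first show that bounded quadratic forms in $\bF$ are nearly constant. For a scalar function $Q$, write $Q^\circ=Q-\int Q$.

\begin{prop}\label{prop:quadratic}
Fix non-zero integers $a,a'$. Let $\bF,\bF'$ be attached to admissible triples $(n,\chi,w)$ and $(n,\chi',w)$ with $|\chi|=|\chi'|$. For $\tau,\tau'\in\R$ and an operator $M$ on $\CH$ of norm at most $1$, put
\[
Q(x):=\big\langle M\bF(ax+\tau),\bF'(a'x+\tau')\big\rangle.
\]
Then $\|Q^\circ\|_1\to0$ as $\lambda\to0$, uniformly in the triples, $\tau$, $\tau'$ and $M$.
\end{prop}
\begin{proof}
The two triples have the same $\nu$ and $\lambda$. Proposition \ref{prop:moment} gives $\|Q\|_{q/2}\ll1$. Fix $1<s<q/2$, and let
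\[
\CM:=\lim_{\epsilon\to0}\ \sup\big\{\|Q^\circ\|_s:Q\text{ as above},\ \lambda\le\epsilon\big\}<\infty.
\]
Suppose that $\CM>0$, and take a sequence of functions $Q$ with $\lambda\to0$ and $\|Q^\circ\|_s\to\CM$. By Lemma \ref{lem:divisor}(1), $\omega(n)\to\infty$. Call a prime $p\mid n$ \emph{large} if at least $\sqrt{\omega(n)}$ prime factors of $n$ are smaller than $p$. The product $n'$ of the large primes is $n^{1-o(1)}$, and eventually no large prime divides $aa'$.

\textbf{Step 1: $Q$ is nearly $1/p$-periodic for every large $p$.} All estimates in this step are uniform over large primes. Inserting \eqref{eq:recF} for both $\bF$ and $\bF'$, we get
\[
Q(x)=\rho_0Q_0(x)+\rho_1Q_1(px)+\text{two cross terms}.
\]
The functions $Q_0$ and $Q_1$ have the same form as $Q$, with modulus $n/p$. In $Q_1$ the operator is $(U')^*MU$ and the shifts are $p\tau,p\tau'$. By \eqref{eq:children}, we have $\|Q_i^\circ\|_s\le\CM+o(1)$.

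One cross term is $\Gamma(x)=\langle\bF_0(ax+\tau),\xi(x)\rangle$, where
\[
\xi(x)=\sqrt{\rho_0\rho_1}\,M^*U'\bF_1'(pa'x+p\tau').
\]
The function $\xi$ is $1/p$-periodic, and $\int\|\xi\|^q\ll1$. Let $A_0$ be the operator of Section \ref{sec:moment} attached to $(n/p,\chi,w)$ and $\ell=p$. Since $p\nmid a$, orthogonality of the additive characters modulo $p$ gives
\[
\Pi_p|\Gamma|^2(x)=\|A_0(ax+\tau)^*\xi(x)\|^2\le\|A_0(ax+\tau)\|_{\mathrm{op}}^2\|\xi(x)\|^2.
\]
As $s\le2$ and $2s\le q$, the inequalities of Jensen and H\"older yield
\[
\|\Gamma\|_s\le\big\|(\Pi_p|\Gamma|^2)^{1/2}\big\|_s\ll\Big(\int\|A_0\|_{\mathrm{op}}^q\Big)^{1/q}.
\]
The parameter $\eta$ of $A_0$ tends to $0$, by \eqref{eq:children} for $\lambda$ and by Lemma \ref{lem:divisor}(2). Proposition \ref{prop:moment} therefore shows that $\|\Gamma\|_s\to0$. The other cross term is treated in the same way. Thus
\[
\|Q^\circ-\rho_0Q_0^\circ-\rho_1Q_1^\circ(p\,\cdot)\|_s\to0.
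\]
A convex combination of two functions of norm at most $\CM+o(1)$ therefore has norm $\CM+o(1)$, and its weights are bounded away from $0$. Since $L^s$ is uniformly convex, the two functions differ by $o(1)$. We conclude that
\begin{equation}\label{eq:periodic}
\|Q^\circ-Q_0^\circ\|_s\to0,\qquad\|Q^\circ-\Pi_pQ^\circ\|_s\to0.
\end{equation}

\textbf{Step 2: $Q$ has small frequencies.} We claim that, along a subsequence, there are a fixed $\gamma\in(0,1)$ and trigonometric polynomials $P$ of mean zero and degree at most $n^{1-\gamma}$ such that $\|Q^\circ-P\|_s\to0$.

If $\log P^+(n)\gg\log n$ along a subsequence, take $p=P^+(n)$ and $P=Q_0^\circ$ in \eqref{eq:periodic}. This polynomial has degree $O(n/p)$, as required.

Otherwise $P^+(n)=n^{o(1)}$. Lemma \ref{lem:divisor}(3), with $\beta_p=\log p/\log P^+(n)$, gives $\nu(d>n^{(1+\rho)/2})\to0$. Deleting these divisors from $\bF$ and $\bF'$ changes $Q$ by $o(1)$ in $L^1$, and leaves a polynomial of degree $D\ll n^{(1+\rho)/2}$. Recall that the de la Vall\'ee Poussin kernel of order $D$ reproduces polynomials of degree at most $D$, has degree $O(D)$, has Fourier coefficients in $[0,1]$, and has $L^1$ norm at most $3$. Let $P$ be its convolution with $Q^\circ$. Then $Q^\circ-P$ tends to $0$ in $L^1$ and is bounded in $L^{q/2}$, so it tends to $0$ in $L^s$. This proves the claim.

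\textbf{Step 3: the contradiction.} Consider the average
\[
\CL:=\frac1{\log n'}\sum_{p\mid n'}(\log p)\Pi_p,
\]
which is a contraction on $L^1$ and on $L^s$. By \eqref{eq:periodic} and Step 2, $\|\CL^kP-P\|_s\to0$ for each fixed $k$.

On the other hand, $\CL$ multiplies a frequency $m\ne0$ by a number in $[0,\log|m|/\log n']$. Let $\CV$ be convolution with the de la Vall\'ee Poussin kernel of order $\lceil n^{1-\gamma}\rceil$, followed by subtraction of the mean. Then $\CV P=P$. For large $n$, the operator $\CL^k\CV$ has norm at most $4$ on $L^1$, and at most $(1-\gamma/2)^k$ on $L^2$. By the Riesz--Thorin theorem, we can fix $k$ so that its norm on $L^s$ is at most $1/2$. Hence $\|P\|_s\le\frac12\|P\|_s+o(1)$. This contradicts $\|P\|_s\to\CM>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take a sequence of sums $S$ with $\lambda\to0$. Since $\|F\|_2\le1$, we may assume that $\|S\|_2^2\to v$. The case $v=0$ is trivial, so let $v>0$. Put
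\[
\bS(x):=\Re\sum_{j=1}^rc_j\bF(a_jx+\tau_j)\in\CH,\qquad S_I(x):=\int_I\bS(x)(t)\dt
\]
for measurable $I\subseteq(0,\infty)$. Then $S_{(0,\infty)}=S$, and Parseval's identity gives
\begin{equation}\label{eq:SI}
\|S_I\|_2^2\ll\nu\big([d,2d)\cap I\ne\emptyset\big).
\end{equation}

Fix an integer $L\ge3$. For $k\in\Z$ let
\[
b_k:=b_0+kL^2,\qquad I_k:=[2^{b_k+L},2^{b_{k+1}-L}),\qquad S_k:=S_{I_k},\qquad S^*:=\sum_kS_k.
\]
By averaging, we can choose $b_0\in\{1,\dots,L^2\}$ so that $[d,2d)\subseteq\bigcup_kI_k$ with $\nu$-probability $1-O(1/L)$. Then \eqref{eq:SI} gives
\begin{equation}\label{eq:blocks}
\|S-S^*\|_2^2\ll1/L,\qquad\sum_k\|S_k\|_2^2\ll1,\qquad\max_k\|S_k\|_2^2\ll L^2\lambda.
\end{equation}

We now replace the blocks by martingale differences. Let $D_k=\E_{b_{k+1}}-\E_{b_k}$ and $\xi_k=D_kS^*$, so that $\sum_k\xi_k=S^*$ in $L^2$. The frequencies of $S_k$ satisfy $2^{b_k+L}\ll|m|\ll2^{b_{k+1}-L}$. By Lemma \ref{lem:dyadic},
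\[
\|D_jS_k\|_2\ll2^{-L|j-k|/2}\|S_k\|_2\qquad(j\ne k).
\]
Since $\xi_k-S_k=\sum_{j\ne k}(D_kS_j-D_jS_k)$, Young's convolution inequality shows that
\begin{equation}\label{eq:mart}
\sum_k\|\xi_k-S_k\|_2^2\ll2^{-L}.
\end{equation}

It remains to control the quadratic variation and the largest increment. For any signs $\varepsilon_k=\pm1$, the operator $M=L^{-2}\sum_k\varepsilon_k\one_{I_k}\one_{I_k}^*$ on $\CH$ has norm at most $1$, and
\[
\sum_k\varepsilon_kS_k(x)^2=L^2\langle M\bS(x),\bS(x)\rangle.
\]
The complex conjugate of $\bF(x)$ is the value at $-x$ of the polynomial attached to $(n,\overline\chi,w)$. So the right side is a fixed linear combination of functions covered by Proposition \ref{prop:quadratic}. For fixed $L$, it follows that
\[
\sup_{(\varepsilon_k)}\Big\|\sum_k\varepsilon_k\big(S_k^2-\|S_k\|_2^2\big)\Big\|_1\to0.
\]
We use this twice. First we take every sign to be $+1$. Then we average over independent uniform signs, using $\E|\sum_k\varepsilon_kt_k|\ge\max_k|t_k|$ and the last bound in \eqref{eq:blocks}. We obtain
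\begin{equation}\label{eq:QV}
\Big\|\sum_kS_k^2-\sum_k\|S_k\|_2^2\Big\|_1\to0,\qquad\int\max_kS_k^2\to0.
\end{equation}

These limits persist if $L\to\infty$ slowly enough along our sequence. By \eqref{eq:mart}, the Cauchy--Schwarz inequality and \eqref{eq:blocks}, they then hold with $\xi_k$ in place of $S_k$. Moreover $\sum_k\|\xi_k\|_2^2=\|S^*\|_2^2\to v$. Hence $\sum_k\xi_k^2\to v$ in $L^1$ and $\int\max_k\xi_k^2\to0$.

After discarding a tail of norm $o(1)$, we may assume that each sequence $(\xi_k)$ is finite. Lemma \ref{lem:McL} shows that $S^*$, and hence $S$, converges in distribution to a centred Gaussian of variance $v$. This proves \eqref{eq:char}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Cha} M.-C. Chang, \emph{The Erd\H os--Szemer\'edi problem on sum set and product set}, Ann. of Math. 157 (2003).
\bibitem{Dav} H. Davenport, \emph{Multiplicative Number Theory}, 3rd ed., Springer, 2000.
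\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006).
\bibitem{Gal} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).
\bibitem{Gor} O. Gorodetsky, \emph{The variance of integers without small prime factors in short intervals}, arXiv:2111.00853.
\bibitem{HS} M. Hausman and H. N. Shapiro, \emph{On the mean square distribution of primitive roots of unity}, Comm. Pure Appl. Math. 26 (1973).
\bibitem{Hoo} C. Hooley, \emph{On the difference between consecutive numbers prime to $n$: II}, Publ. Math. Debrecen 12 (1965).
\bibitem{Leh} D. H. Lehmer, \emph{The distribution of totatives}, Canad. J. Math. 7 (1955).
\bibitem{Let} P. Letendre, \emph{Relations in the set of divisors of an integer $n$}, arXiv:2404.17424.
\bibitem{LP} F. Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris 303 (1986).
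\bibitem{McL} D. L. McLeish, \emph{Dependent central limit theorems and invariance principles}, Ann. Probab. 2 (1974).
\bibitem{MS} H. L. Montgomery and K. Soundararajan, \emph{Primes in short intervals}, Comm. Math. Phys. 252 (2004).
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. 123 (1986).
\bibitem{OZ} R. Olkiewicz and B. Zegarli\'nski, \emph{Hypercontractivity in noncommutative $L_p$ spaces}, J. Funct. Anal. 161 (1999).
\bibitem{PZ} A. Perelli and U. Zannier, \emph{An extremal property of the M\"obius function}, Arch. Math. 53 (1989).
\bibitem{Pet} V. V. Petrov, \emph{Sums of Independent Random Variables}, Springer, 1975.
\bibitem{PS} W. Philipp and W. Stout, \emph{Almost sure invariance principles for partial sums of weakly dependent random variables}, Mem. Amer. Math. Soc., no. 161 (1975).
\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, in Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003.
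\bibitem{SX} K. Soundararajan and M. W. Xu, \emph{Central limit theorems for random multiplicative functions}, J. Anal. Math. 151 (2023).
\bibitem{Var} N. Th. Varopoulos, \emph{Hardy--Littlewood theory for semigroups}, J. Funct. Anal. 63 (1985).
\bibitem{Vij} T. Vijayaraghavan, \emph{On a problem in elementary number theory}, J. Indian Math. Soc. 15 (1951).
\end{thebibliography}

\end{document}
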